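# A new exponential upper bound in Borsuk's problem, and five parts in dimension four for large circumradius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b_n$ be the Borsuk number of $\mathbb R^n$. We prove that $b_n\le 1.175^n$ for all large $n$, an exponential improvement of Schramm's 1988 bound $(1.2247\ldots+o(1))^n$. We also prove the explicit bound $b_n\le 2n^{3/2}\log(9n)\,2^{n/4}$ for $n\ge15$, which improves the best known bound in each of these dimensions. In $\mathbb R^4$ we reduce Chalmers's six parts to the optimal five throughout his range of large circumradius. We do not determine $b_4$. No proof uses a computer.

## 1. Introduction

Let $b_n$ be the least number such that every set of diameter one in $\mathbb R^n$ can be partitioned into $b_n$ sets of smaller diameter. Borsuk asked whether $b_n=n+1$. This holds for $n\le3$. It fails for large $n$ by Kahn and Kalai [KK], and for every $n\ge9$ by the recent preprint [O].

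### Previous upper bounds

- **Dimension four.** Lassak's bound $b_n\le2^{n-1}+1$ [L] gives $b_4\le9$. This was lowered to $8$ by Tolmachev and Voronov [TV], to $7$ by Arman, Bondarenko, Prymak and Radchenko [ABPR], and to $6$ by Chalmers [C] and, independently, Tolmachev [T].
- **Dimensions $5\le n\le19$.** The best bounds are Tolmachev's [T].
- **Dimensions $n\ge20$.** The best explicit bound is Schramm's [S]:
$$b_n\le5n^{3/2}(4+\log n)(3/2)^{n/2}.$$
He proved it as a bound on the illumination number of bodies of constant width. Bourgain and Lindenstrauss [BL] obtained the same base $\sqrt{3/2}=1.2247\ldots$ by covering with balls. To our knowledge this base has not been improved since.

### New results

**Theorem 1.** *For every $\beta>\sqrt{8093/5868}=1.17438\ldots$ there is $\delta>0$ such that, for all large $n$, every set of diameter one in $\mathbb R^n$ can be partitioned into at most $\beta^n$ sets of diameter at most $1-\delta$. In particular, $b_n\le1.175^n$ for all large $n$.*

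**Theorem 2.** *For every $n\ge15$,*
$$b_n\le2n^{3/2}\log(9n)\,2^{n/4}.$$
*The illumination number of every body of constant width in $\mathbb R^n$ is at most twice this quantity.*

Here $2^{1/4}=1.1892\ldots$ and logarithms are natural. Both bounds are smaller than Schramm's for every $n\ge15$. The comparison with [T] is as follows.

| $n$ | 15 | 16 | 17 | 18 | 19 |
|---|---|---|---|---|---|
| Tolmachev | 7745 | 13729 | 24337 | 48673 | 97345 |
| Theorem 2, rounded up | 7669 | 10179 | 13418 | 17583 | 22917 |

A set of diameter one in $\mathbb R^4$ has squared circumradius $r\le2/5$. The main new geometric step in [C] gives six parts when $r\ge r_+:=1957/5000$. We show that five suffice in the same range.

**Theorem 3.** *Every set of diameter one in $\mathbb R^4$ with squared circumradius at least $1957/5000$ can be partitioned into at most five sets of smaller diameter.*

The regular simplex shows that five is optimal. Theorem 3 sharpens the six-part theorem only in this range: it does not decide whether $b_4$ is $5$ or $6$. We obtain no new bound on $b_n$ itself for $4\le n\le14$.

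### Method

Following Schramm, we illuminate with random directions. This requires a lower bound for the measure of the polar of a cone of angular diameter about $60^\circ$; see [HPS] for the related spherical volume problem. Our new tool is an inequality between the Hermite components of the gradient of a convex function (Lemma 4). Applied to one cone at a time, it gives Theorem 2. Applied to an average over the points of the set, it gives Theorem 1.

The proof of Theorem 3 is independent of these arguments. It develops the second-moment method of [ABPR] and [C].

**Notation.** $G$ is a standard Gaussian vector in $\mathbb R^n$. For a nonempty compact set $V$, put
$$h_V(z)=\max_{v\in V}\langle v,z\rangle,\qquad V^-=\{z:h_V(z)<0\}.$$
For almost every $z$ we have $\nabla h_V(z)\in V$ and $h_V(z)=\langle\nabla h_V(z),z\rangle$.

## 2. Two Gaussian lemmas

**Lemma 4.** *Let $f:\mathbb R^n\to\mathbb R$ be convex and Lipschitz, and let $T=\nabla f$. Suppose that $\langle T(z),T(z')\rangle\ge c$ for almost all $(z,z')$. Put*
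$$s=\mathbb E\,T(G),\qquad v=\mathbb E|T(G)-s|^2,\qquad w=n^{-1/2}\,\mathbb E\langle T(G),G\rangle .$$
*Then*
$$(t+t^2)\,w^2\le|s|^2-c+t^2v\qquad(0<t<1),\tag{1}$$
$$\tfrac{163}{180}\,w^2\le|s|^2-c+\tfrac{11}{36}\,v.\tag{2}$$

*Proof.* We use standard properties of Hermite expansions; see [J]. Write $T=\sum_{j\ge0}T_j$, where $T_j$ is the Hermite component of degree $j$, and put $a_j=\mathbb E|T_j(G)|^2$. Then $a_0=|s|^2$ and $\sum_{j\ge1}a_j=v$. Also $w^2\le a_1$, by Cauchy–Schwarz applied to $\mathbb E\langle T_1(G),G\rangle$.

Let $G'$ be an independent copy of $G$. For $|\rho|<1$, Mehler's formula and the hypothesis give
$$k(\rho):=\sum_{j\ge0}a_j\rho^j=\mathbb E\big\langle T(G),\,T\big(\rho G+\sqrt{1-\rho^2}\,G'\big)\big\rangle\ge c.$$
Hence $c\le k(-t)\le a_0-ta_1+t^2(v-a_1)$, which proves (1).

For (2), we first show that convexity forces $k'(-t)\ge0$ for $0<t<1$. The function $z\mapsto\mathbb Ef(\sqrt t\,z+\sqrt{1-t}\,G)$ is smooth and convex, and its gradient is $\sum_jt^{(j+1)/2}T_j$. So its Hessian
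$$H=\sum_{j\ge1}t^{(j+1)/2}DT_j$$
is positive semidefinite everywhere.

The entries of $DT_j$ are combinations of Hermite polynomials of degree $j-1$, and $\mathbb E\|DT_j(G)\|_{\rm HS}^2=ja_j$. Thus the series converges in $L^2$, its terms are orthogonal, and $DT_j(-z)=(-1)^{j-1}DT_j(z)$. A product of two positive semidefinite matrices has nonnegative trace, so
$$0\le\mathbb E\operatorname{tr}\big(H(G)H(-G)\big)=\sum_{j\ge1}(-1)^{j-1}t^{j+1}ja_j=t^2k'(-t).$$

It follows that
$$c\le k\big(-\tfrac56\big)+\tfrac7{30}\,k'\big(-\tfrac56\big)=\sum_{j\ge0}q_ja_j,\qquad q_j=\Big(-\frac56\Big)^{j-1}\frac{7j-25}{30}.$$
We have $q_0=1$, $q_1=-\frac35$ and $q_2=\frac{11}{36}$. Moreover, $q_j<0$ for $j=3$ and for even $j\ge4$. For odd $j\ge5$, the ratio
$$\frac{q_{j+2}}{q_j}=\frac{25}{36}\cdot\frac{7j-11}{7j-25}$$
exceeds one only for $j=5,7$. So for these indices
$$q_j\le q_9=\big(\tfrac56\big)^8\cdot\tfrac{19}{15}<0.3<\tfrac{11}{36}.$$
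Therefore $c\le a_0-\frac35a_1+\frac{11}{36}(v-a_1)$. Since $\frac35+\frac{11}{36}=\frac{163}{180}$, this proves (2). ∎

The next lemma uses a theorem of Kwapień [K]: if $f$ is convex and $f(G)$ is integrable, then $\mathbb P\big(f(G)\le\mathbb Ef(G)\big)\ge\frac12$.

**Lemma 5.** *Let $n\ge3$ and $\lambda>0$, and let $V\subset\mathbb R^n\setminus\{0\}$ be nonempty and compact. Suppose that $\mathbb Eh_V(G+a)\le0$ for some $a$ with $|a|^2\le\lambda n$. Then*
$$\mathbb P(G\in V^-)\ge\frac{(1+\lambda)^{-n/2}}{\sqrt{2\pi n\,\big(1+\frac{\lambda n}{n-2}\big)}}.$$

*Proof.* The set $\{h_V=0\}$ lies in the boundary of the convex cone $\{h_V\le0\}$, so it has measure zero. Kwapień's theorem therefore gives $\mathbb P(G+a\in V^-)\ge\frac12$.

We may assume that $a=|a|e_1$. Let $D$ be the circular cone about $e_1$ with half-angle $\varphi<\pi/2$, where $\cot^2\varphi=\lambda n/(n-2)$. Put $\rho=\sqrt{n-2}$ and $R=|(G_2,\dots,G_n)|$. Since $|a|\le\rho\cot\varphi$,
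$$\mathbb P(G+a\in D)\le\mathbb P\big(G_1\ge(R-\rho)\cot\varphi\big).$$
The density $q$ of $R$ is proportional to $x^{n-2}e^{-x^2/2}$ on $x>0$. It satisfies $q(\rho+x)\ge q(\rho-x)$ for all $x\ge0$, because $\rho^2\log\frac{\rho+x}{\rho-x}\ge2\rho x$ for $0\le x<\rho$. The function $x\mapsto\mathbb P(G_1\ge x\cot\varphi)-\frac12$ is odd, and negative for $x>0$. Hence
$$\mathbb P(G+a\in D)\le\tfrac12\le\mathbb P(G+a\in V^-).$$

The direction of $G+a$ has a density on $S^{n-1}$ proportional to
$$u\mapsto\int_0^\infty x^{n-1}e^{-x^2/2+x|a|u_1}\,dx,$$
which is nondecreasing in $u_1$. Its values on $V^-\setminus D$ are therefore no larger than its values on $D\setminus V^-$. Since the first set has at least as much probability as the second, it has at least as much spherical measure. Thus $\mathbb P(G\in V^-)\ge\mathbb P(G\in D)$.

Let $\kappa_n$ be the volume of the unit ball. Projecting the cap $D\cap S^{n-1}$ onto $e_1^\perp$ and using $\kappa_{n-1}/\kappa_n\ge\sqrt{n/(2\pi)}$ gives
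$$\mathbb P(G\in D)\ge\frac{\kappa_{n-1}}{n\kappa_n}\sin^{n-1}\varphi\ge\frac{\sin^{n-1}\varphi}{\sqrt{2\pi n}}.$$
Finally, $1/\sin^2\varphi=1+\frac{\lambda n}{n-2}$ and $\big(1+\frac{\lambda n}{n-2}\big)^{n-2}\le(1+\lambda)^n$. ∎

## 3. Proof of Theorem 2

**Proposition 6.** *Let $0<c<1$, and let $V$ be a nonempty compact set of unit vectors whose pairwise inner products are at least $c$. Then the hypothesis of Lemma 5 holds with $1+\lambda=c^{-1/2}$.*

*Proof.* The function $\Psi(a)=\mathbb Eh_V(G+a)$ is smooth and convex. For $u\in V$ we have $\Psi(-\ell u)\le\sqrt n-\ell c$, which tends to $-\infty$ as $\ell\to\infty$. So $\{\Psi\le0\}$ is nonempty and $\nabla\Psi$ never vanishes.

Let $a$ be the point of $\{\Psi\le0\}$ nearest the origin. We may assume $a\ne0$. Then $\Psi(a)=0$, and $a$ is a negative multiple of $s=\nabla\Psi(a)$.

Apply Lemma 4 to $f(z)=h_V(z+a)$. Here $T\in V$ almost everywhere, so $v=1-|s|^2$, and
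$$0=\Psi(a)=\mathbb E\langle T(G),G+a\rangle=w\sqrt n-|s||a|.$$
Inequality (1) with $t=\sqrt c$ reads $(\sqrt c+c)w^2\le(1-c)|s|^2$. Hence
$$\frac{|a|^2}n=\frac{w^2}{|s|^2}\le\frac{1-c}{\sqrt c+c}=c^{-1/2}-1.\qquad∎$$

We use the following standard facts [MMO]. Every set of diameter one lies in a convex body $W$ of constant width one, and $W$ has diameter one. For each unit vector $u$ there is a unique point $x(u)\in\partial W$ with outer normal $u$, and $x(u)-x(-u)=u$. The pairs at distance one in $W$ are exactly the pairs $\{x(u),x(-u)\}$. A vector $g$ illuminates a boundary point exactly when $\langle g,u\rangle<0$ for every outer unit normal $u$ at that point.

Let $d=x(u)-x(u')$. Since $x(u)-u$ and $x(u')-u'$ lie in $W$,
$$|u-d|\le1,\qquad|u'+d|\le1,\qquad|u-u'-d|\le1.$$
Squaring and adding the first two inequalities gives $|d|^2\le\langle d,u-u'\rangle$. Together with the third, this yields
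$$|x(u)-x(u')|\le|u-u'|\le1+|x(u)-x(u')|.\tag{3}$$

Let $n\ge15$ and $\varepsilon=1/(3n)$. By the usual volume argument, $S^{n-1}$ is covered by a family $\mathcal Z$ of at most $(1+4/\varepsilon)^n\le(13n)^n$ nonempty closed subsets of diameter at most $\varepsilon$. For $Z\in\mathcal Z\cup(-\mathcal Z)$, put
$$V_Z=\{u\in S^{n-1}:x(u)\in x(Z)\}.$$
This compact set contains $Z$, and by (3) its diameter is at most $1+\varepsilon$. Its pairwise inner products are therefore at least
$$1-\tfrac12(1+\varepsilon)^2\ge c:=\tfrac12\big(1-\tfrac{0.68}n\big).$$
For $n\ge15$ we have $(2c)^{n/4}\ge0.84$ and $(c^{-1/2}-1)\frac n{n-2}\le0.52$; in both cases the worst value is at $n=15$. Proposition 6 and Lemma 5 give
$$\mathbb P(G\in V_Z^-)\ge\frac{0.84\cdot2^{-n/4}}{\sqrt{3.04\,\pi n}}\ge p:=\frac{2^{-n/4}}{3.7\sqrt n}.$$

**Illumination.** Take $\lfloor n\log(13n)/p\rfloor+1$ independent Gaussian vectors. By the union bound, with positive probability every cone $V_Z^-$ with $Z\in\mathcal Z$ contains one of them. Such vectors illuminate all of $\partial W$.

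**Partition.** We save a factor of two using an idea from [C]: it suffices to cover one endpoint of each diameter, since the remaining points form a single part.

The cones $V_Z^-$ and $V_{-Z}^-$ are disjoint, because $V_Z$ and $V_{-Z}$ contain opposite vectors. So there are $M=\lfloor n\log(13n)/(2p)\rfloor+1$ vectors $g_1,\dots,g_M$ such that each union $V_Z^-\cup V_{-Z}^-$ with $Z\in\mathcal Z$ contains one of them. Put
$$F_i=\bigcup\{x(Z):Z\in\mathcal Z\cup(-\mathcal Z),\ g_i\in V_Z^-\}.$$
If $x(u)\in F_i$, then $\langle g_i,u\rangle<0$. Thus the compact set $F_i$ contains no pair at distance one, and it lies in an open set $O_i$ of diameter less than one.

Every pair at distance one in $W$ meets some $F_i$. Hence the compact set $W\setminus\bigcup_iO_i$ also has diameter less than one, and
$$b_n\le M+1\le1.85\,n^{3/2}\log(13n)\,2^{n/4}+2.$$
For $n\ge15$ we have $2\log(9n)-1.85\log(13n)>0.05$ and $n^{3/2}2^{n/4}>700$. Both assertions of Theorem 2 follow. ∎

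## 4. Proof of Theorem 1

Put
$$\theta=\frac{11}{36},\qquad\lambda_*=\frac{180}{163}\Big(\frac14+\theta^2\Big)=\frac{2225}{5868},$$
so that $1+\lambda_*=8093/5868$. Fix a large integer $m$ and put $\eta=1/m$. Constants in $O(\cdot)$ are absolute. The notation $o(\cdot)$ refers to $n\to\infty$ with $\eta$ fixed, uniformly over all sets considered. We always take $n$ large in terms of $\eta$.

Call two points *adjacent* if $|x-y|^2\ge1-2\eta$. A set is *independent* if it contains no adjacent pair.

**Proposition 7.** *Every nonempty finite set $X\subset\mathbb R^n$ of diameter at most one has an independent subset of size at least*
$$e^{-o(n)}\big(1+\lambda_*+O(\eta)\big)^{-n/2}|X|.$$

*Proof.*

**Step 1: a thin shell with small covariance.** Translate $X$ so that the function $z\mapsto\sum_{x\in X}e^{-\sqrt n|x-z|^2}$ attains its maximum at $0$. Let $\nu$ be the probability measure on $X$ proportional to $e^{-\sqrt n|x|^2}$. The first- and second-order conditions at the maximum give
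$$\mathbb E_\nu x=0,\qquad\mathbb E_\nu\langle x,b\rangle^2\le\frac{|b|^2}{2\sqrt n}\quad(b\in\mathbb R^n).$$
In particular $0\in\operatorname{conv}X$. Hence $|x|\le1$ on $X$, and $\nu(x)\le e^{\sqrt n}/|X|$.

For some $r\in\{\eta,2\eta,\dots,1\}$, the shell $S=\{x\in X:r-\eta\le|x|^2\le r\}$ has $\nu(S)\ge\eta$. Let $\mu$ be $\nu$ conditioned on $S$. Then
$$\mu(x)\le\frac{me^{\sqrt n}}{|X|},\qquad\mathbb E_\mu\langle x,b\rangle^2\le\frac{m|b|^2}{\sqrt n}.\tag{4}$$
By the first inequality, it suffices to find an independent subset of $S$ of $\mu$-measure at least $e^{-o(n)}(1+\lambda_*+O(\eta))^{-n/2}$. We may assume that $S$ contains an adjacent pair, so $4r\ge1-2\eta$.

Put $U=\frac12-r$. Then
$$\langle x,y\rangle\ge-U-\eta\ \text{ for all }x,y\in S,\qquad\langle x,y\rangle\le-U+\eta\ \text{ for adjacent }x,y\in S.\tag{5}$$
By (4), $|\mathbb E_\mu x|^2\le m/\sqrt n\le\eta$. Averaging the first inequality of (5) therefore gives $U\ge-2\eta$. Also $U\le r+\eta$, since $4r\ge1-2\eta$.

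For $x\in S$, let $N(x)$ consist of the points of $S$ adjacent to $x$, together with the auxiliary point $x^*=-(U/r)x$. For all $x,x'\in S$, $y\in N(x)$ and $y'\in N(x')$,
$$|y|^2\le r+O(\eta),\qquad\langle x,y\rangle=-U+O(\eta),\qquad\langle y,y'\rangle\ge-U-O(\eta).\tag{6}$$
For points of $S$ this follows from (5). For auxiliary points, use $|x^*|\le|U|/\sqrt r\le\sqrt r+O(\eta)$ and $|\langle x^*,y'\rangle|\le|U|+O(\eta)\le U+O(\eta)$.

**Step 2: a small common shift.** Write $h_x=h_{N(x)}$ and $\Psi(b)=\mathbb E_\mu\mathbb E\,h_x(G+b)$. Let $b$ minimise the smooth convex function $\Psi$ on the ball $|b|\le n^{5/8}$. By (4),
$$\mathbb E_\mu\langle x,b\rangle^2\le mn^{3/4}=o(n).\tag{7}$$
Since $x^*\in N(x)$ and $|U/r|\le2$,
$$\mathbb E\,h_x(G+b)\ge-2|\langle x,b\rangle|.\tag{8}$$
Thus $\Psi(b)\ge-o(\sqrt n)$, while $\Psi(0)\le2\sqrt n$.

Let $s=\nabla\Psi(b)$. Optimality of $b$ gives $\langle s,b\rangle=-n^{5/8}|s|$, and convexity gives $\Psi(0)\ge\Psi(b)-\langle s,b\rangle$. Therefore
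$$|s|=O(n^{-1/8}),\qquad\langle s,b\rangle\le0.\tag{9}$$

**Step 3: the average width of a neighbourhood.** Apply Lemma 4 to $f(z)=\mathbb E_\mu h_x(z+b)$. Its gradient is $T=\mathbb E_\mu T_x$, where $T_x(z)=\nabla h_x(z+b)$ lies in $N(x)$ for almost every $z$. By (6) we may take $c=-U-O(\eta)$. The mean of $T(G)$ is the vector $s$ in (9).

The vector $\mathbb ET_x(G)$ has inner product $-U+O(\eta)$ with $x$, so its squared norm is at least $U^2/r-O(\eta)$. By Jensen's inequality and (6),
$$v\le\mathbb E_\mu\big(\mathbb E|T_x(G)|^2-|\mathbb ET_x(G)|^2\big)\le r-\frac{U^2}r+O(\eta)=1-\frac1{4r}+O(\eta).$$
Multiplying (2) by $4r$ gives
$$\begin{aligned}\tfrac{163}{180}\cdot4rw^2&\le4r\big(\tfrac12-r\big)+\theta(4r-1)+O(\eta)\\&=\tfrac14+\theta^2-\big(2r-\tfrac12-\theta\big)^2+O(\eta).\end{aligned}$$
Hence $w\le w_*+O(\eta)$, where $w_*=\sqrt{\lambda_*/(4r)}$. By (9),
$$\Psi(b)=\mathbb E\langle T(G),G+b\rangle\le w\sqrt n\le\big(w_*+O(\eta)\big)\sqrt n.\tag{10}$$

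**Step 4: local maxima of a random linear function.** Let $S'=\{x\in S:|\langle x,b\rangle|\le\eta\sqrt n\}$. By (7), $\mu(S')=1-o(1)$. For $x\in S'$, put
$$W_x=\mathbb E\,h_x(G+b)+2\eta\sqrt n.$$
By (8), $W_x\ge0$. By (7), (8) and (10),
$$\sum_{x\in S'}\mu(x)W_x\le\Psi(b)+2\eta\sqrt n+2\,\mathbb E_\mu|\langle x,b\rangle|\le\big(w_*+O(\eta)\big)\sqrt n.$$
By Markov's inequality, $W_x$ exceeds $1+3\eta$ times the right side on a set of measure at most $1/(1+3\eta)\le1-2\eta$. So there is $S''\subset S'$ with $\mu(S'')\ge\eta$ on which $W_x\le(w_*+O(\eta))\sqrt n$.

The random set
$$I=\{x\in S':\langle x,G\rangle>\langle y,G\rangle\text{ for every }y\in S'\text{ adjacent to }x\}$$
is always independent. Fix $x\in S''$ and put $V=\{y-x:y\in S'\text{ adjacent to }x\}$. If $V$ is empty, then $x\in I$ always. Otherwise, $x\in I$ exactly when $G\in V^-$.

For $y-x\in V$, (5) gives $\langle y-x,x\rangle\le-\frac12+2\eta$. So for $\ell\ge0$,
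$$\langle y-x,\,G+\ell x\rangle\le h_x(G+b)+\eta\sqrt n-\langle x,G\rangle-\ell\big(\tfrac12-2\eta\big).$$
Take $\ell=W_x/(\frac12-2\eta)$. Then $\mathbb Eh_V(G+\ell x)\le0$, and
$$|\ell x|^2\le\big(4rw_*^2+O(\eta)\big)n=\big(\lambda_*+O(\eta)\big)n.$$
Lemma 5 gives
$$\mathbb P(x\in I)\ge e^{-o(n)}\big(1+\lambda_*+O(\eta)\big)^{-n/2}.$$
Since $\mu(S'')\ge\eta$, the expectation of $\mu(I)$ satisfies a bound of the same form. So does $\mu(I)$ for some value of $G$. ∎

*Proof of Theorem 1.* Let $K$ have diameter one, and let $X\subset K$ be a maximal set with pairwise distances greater than $\eta/8$. A volume comparison gives $|X|\le(1+16/\eta)^n$.

Let $p$ be the proportion guaranteed by Proposition 7. Applying that proposition repeatedly to the remaining points partitions $X$ into at most
$$1+p^{-1}\log|X|\le e^{o(n)}\big(1+\lambda_*+O(\eta)\big)^{n/2}$$
independent sets. Assign each point of $K$ to a point of $X$ within distance $\eta/8$. The resulting parts have diameter at most $\sqrt{1-2\eta}+\eta/4\le1-3\eta/4$.

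Given $\beta>\sqrt{1+\lambda_*}$, choose $\eta$ so small that the number of parts is at most $\beta^n$ for all large $n$, and take $\delta=3\eta/4$. ∎

## 5. Proof of Theorem 3

We may assume that the set $K$ is compact and that its smallest enclosing ball is centred at $0$, with squared radius $r\ge r_+=0.3914$. There are at most five points $p_i\in K$ and weights $\lambda_i>0$ with
$$|p_i|^2=r,\qquad\sum_i\lambda_i=1,\qquad\sum_i\lambda_ip_i=0;$$
see [ABPR, Lemma 2]. We show that none of the compact sets
$$K_i=\{x\in K:\langle x,p_i\rangle\ge\langle x,p_j\rangle\text{ for all }j\}$$
contains a pair at distance one. These sets cover $K$, so this proves the theorem.

**The second moment.** Put
$$M=\sum_i\lambda_ip_ip_i^{\mathsf T},\qquad\Phi(x)=x^{\mathsf T}Mx,\qquad U=\tfrac12-r.$$
We recall the argument of [ABPR, Lemma 6]. If $e$ is a unit eigenvector of $M$ with eigenvalue $\sigma$, then
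$$0\le\sum_{i,j}\lambda_i\lambda_j\big(1-|p_i-p_j|^2\big)\langle p_i-p_j,e\rangle^2=4\sigma(U-\sigma).$$
Applying this to the largest eigenvalue shows that $N=UI-M$ is positive semidefinite. Its trace is $\tau=2-5r$, so $r\le\frac25$. Since $r\ge r_+>\frac9{23}$, we also have $\tau\le\frac25U$.

**A diametral pair in one cell.** Suppose that $x,y\in K_i$ and $|x-y|=1$. Write $p=p_i$ and
$$x=m+\tfrac u2,\qquad y=m-\tfrac u2,\qquad s=|m|,\qquad d=\langle m,u\rangle,\qquad C=\tfrac34-r-s^2.$$
We may assume $d\ge0$. The condition $|x|^2\le r$ gives
$$s^2+d\le r-\tfrac14\le\tfrac3{20},\qquad\tfrac15\le C-d\le C\le\tfrac38.\tag{11}$$

The numbers $\langle x,p_j\rangle$ have weighted mean zero. They are at most $\langle x,p\rangle$, and they are at least $-(C-d)/2$ because $|x-p_j|\le1$. Average the nonnegative products
$$\big(\langle x,p_j\rangle+\tfrac{C-d}2\big)\big(\langle x,p\rangle-\langle x,p_j\rangle\big),$$
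and argue likewise for $y$. This gives
$$\Phi(x)\le\tfrac12(C-d)\langle x,p\rangle,\qquad\Phi(y)\le\tfrac12(C+d)\langle y,p\rangle.$$
Put $k=d/C\in[0,1)$ and $z=m+ku/2$. Adding the two inequalities with weights $1+k$ and $1-k$ gives
$$2\Phi(z)+\tfrac12(1-k^2)\Phi(u)\le(1-k^2)\,C\langle m,p\rangle.$$
Divide by $1-k^2$ and use $\Phi(z)\ge0$. With $A=2zz^{\mathsf T}+\frac12uu^{\mathsf T}$, we obtain
$$\operatorname{tr}(MA)\le Cs\sqrt r.\tag{12}$$

**A lower bound for the trace.** Put $D=\langle z,u\rangle=d\big(1+\frac1{2C}\big)$. By (11), $\frac73d\le D\le\frac72d$. The component of $z$ orthogonal to $u$ has squared norm $s^2-d^2$, so
$$\operatorname{tr}A=\tfrac12+2s^2+2(D^2-d^2).$$
If $e$ is a unit vector whose component orthogonal to $u$ has norm $t$, then Cauchy–Schwarz gives
$$\langle z,e\rangle^2\le(D+st)^2\le\frac{D^2}{1-4s^2}+\frac{t^2}4.$$
Hence $\lambda_{\max}(A)\le\frac12+\frac{2D^2}{1-4s^2}$. Also
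$$\operatorname{tr}(MA)=U\operatorname{tr}A-\operatorname{tr}(NA)\ge U\operatorname{tr}A-\tau\lambda_{\max}(A).$$
Define
$$F(r,s)=2r-\tfrac34+(1-2r)s^2-s\sqrt r\,\big(\tfrac34-r-s^2\big).$$
Substituting into (12), and then using $\tau\le\frac25U$ and $D^2-d^2\ge\frac45D^2$, yields
$$F(r,s)\le\frac{2\tau D^2}{1-4s^2}-2U(D^2-d^2)\le\frac45UD^2\Big(\frac1{1-4s^2}-2\Big).$$
If $s^2>\frac18$, then (11) gives $d\le\frac1{40}$, so $D<\frac1{10}$. Moreover, $1-4s^2\ge\frac25$ and $U<\frac18$. Consequently
$$F(r,s)\le0\ \text{ if }s^2\le\tfrac18,\qquad F(r,s)\le0.0005\ \text{ if }s^2>\tfrac18.\tag{13}$$

**The contradiction.** For $r_+\le r\le\frac25$ and $s^2\le\frac3{20}$,
$$\partial_rF=2-2s^2+s\sqrt r-\frac{sC}{2\sqrt r}>0.$$
Since $\sqrt{r_+}<0.62563$, it follows that
$$F(r,s)\ge g(s):=0.0328+0.2172s^2-0.62563\,(0.3586s-s^3).$$
We have $g(\frac14)>0.00006$, $0<g'(\frac14)<0.002$, and $g''>0.4$ on $[0,\infty)$. Therefore
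$$g(s)>0.00006+g'\big(\tfrac14\big)\big(s-\tfrac14\big)+0.2\big(s-\tfrac14\big)^2.$$
The right side is positive for every $s$. It exceeds $0.002$ when $s^2>\frac18$, since then $s>0.35$. This contradicts (13) in both cases. ∎
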